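\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\BC}{\mathbb C}
\newcommand{\BM}{\mathbb M}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\CC}{\mathcal C}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Gal}{Gal}
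\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[The Tate--Voloch conjecture for mixed Shimura varieties]{The Tate--Voloch conjecture for mixed Shimura varieties, with uniform bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Tate--Voloch theorem on every mixed Shimura variety, at every prime and every level. It applies to the special points whose Frobenius torus and Mumford--Tate torus have the same centralizer, and it fails for the Hecke orbit of any other special point. This contains Qiu's theorem on ordinary CM points of Siegel moduli spaces, and confirms his expectation about torsion points over $\mu$-ordinary CM points. The subvariety may be defined over any complete extension of $\BC_p$. For equations with integer coefficients the lower bound is polynomial in the height, with an exponent that is optimal in general.
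\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Qiu \cite{Qiu} proved that ordinary CM points of a product of Siegel moduli spaces cannot approach a subvariety $p$-adically without lying on it. We extend this theorem to all mixed Shimura varieties, including those of exceptional type. We also find the largest Hecke-stable set of special points for which it holds, and control how the bound depends on the subvariety.

\subsection{Tate--Voloch conjecture}
Fix a prime $p$ and embeddings $\BC\supset\Qb\subset\Qb_p\subset\BC_p$. Throughout, $\Omega$ is an arbitrary complete algebraically closed valued extension of $\BC_p$. Let $S$ be a mixed Shimura variety over $\Qb$, attached to a datum $(P,X)$ and any level.

A special point $x=[h,g]$ of $S$ has a Mumford--Tate torus $T_h\subset P$ and a Hodge cocharacter $\mu_h$. Its \emph{Frobenius torus} $\Phi_h$ is the smallest $\BQ$-subtorus of $T_h$ through which the product of the $\Gal(\Qb_p/\BQ_p)$-conjugates of $\mu_h$ factors. We call $x$ \emph{$p$-regular} if $\Phi_h$ and $T_h$ have the same centralizer in $P$.

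\begin{thm}\label{main}
(1) For each closed subvariety $Z$ of $S_\Omega$ there is $c>0$ such that every $p$-regular special point $x$ with $d(x,Z)\leq c$ lies on $Z$.

(2) If a special point is not $p$-regular, then its prime-to-$p$ Hecke orbit has an accumulation point $z\in S(\Qb_p)$. So the conclusion of (1) fails for this orbit and $Z=\{z\}$.
\end{thm}

To define the distance, fix a locally closed embedding of $S$ in a projective space and represent $x$ by a vector $v$ of sup norm $1$. Then $d(x,Z)$ is the supremum of $|Q(v)|$ over the homogeneous polynomials $Q$ that vanish on $Z$ and have coefficients of absolute value at most $1$. This is the distance of \cite{Qiu} for the model given by the closure of $S$ in the projective space. Special points are $p$-adically bounded (Lemma \ref{bounded}), so the choice of model does not matter.

In a Siegel moduli space, a CM abelian variety is $p$-regular exactly when its geometric endomorphism algebra does not grow under reduction. Ordinary and $\mu$-ordinary CM points are $p$-regular (Lemma \ref{examples}). A special point of a mixed Shimura variety is $p$-regular if and only if its image in the pure quotient is (Lemma \ref{regular}). Thus Theorem \ref{main} contains the main theorem of \cite{Qiu}. It also contains the following statement, which is expected in the introduction of \cite{Qiu} for varieties of PEL type.

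\begin{cor}\label{kuga}
Let $S_0$ be a Shimura variety of Hodge type and neat level whose group is unramified at $p$. Let $A\to S_0$ be a fiber power of the universal abelian scheme, and $Z\subset A_\Omega$ a closed subvariety. Consider the torsion points in the fibers over the $\mu$-ordinary CM points. Those outside $Z$ are bounded away from $Z$.
\end{cor}

\begin{rmk}
(1) Habegger \cite{Hab} treated powers of the modular curve, and showed that supersingular CM points must be excluded there. Theorem \ref{main} (2) is the general form of his example. See \cite{Vol} for a survey.

(2) The original conjecture is about torsion points of semi-abelian varieties. Tate and Voloch \cite{TV} proved it for tori, and Scanlon \cite{Sca1,Sca2} proved it for semi-abelian varieties over $\Qb_p$. If the reductive quotient of $P$ is a torus, all special points are $p$-regular, and we recover the cases of tori and CM abelian varieties. Scanlon \cite{Sca4} also proved a local Andr\'e--Oort theorem for the universal abelian variety.

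(3) On modular curves and Shimura curves, $p$-adic limits of CM points are studied in \cite{HMR,Dis}.
\end{rmk}

\subsubsection*{Idea of the proof of Theorem \ref{main}}
Along an ultrafilter, a sequence $(x_n)$ of $p$-regular points approaches a smallest subvariety $Z$ over $\Qb$. We show that $Z$ is special and contains almost all $x_n$. There are two steps.

The first step shows that $p$-regular points cannot approach a special subvariety from outside. We join $x_n$ to the subvariety by a disc of fixed radius. By a theorem of Shimizu \cite{Shi}, crystalline Frobenius is constant on this disc, so the Frobenius torus of $x_n$ lies in the group of the subvariety. We also prove that the Hodge cocharacters of special points are bounded in the de Rham realization, whatever their conductors are. These two facts lead to a problem about closed orbits. No Serre--Tate coordinates or moduli interpretation are needed.

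The second step shows that a Hodge generic $Z$ is a component of $S$. The local Galois group moves $x_n$ by Hecke operators at $p$. In the limit these produce a unipotent group stabilizing $Z$ at infinite level. Ratner's theorem and the Ax--Lindemann theorem then allow us to pass to a quotient of $S$.

Several ideas come from earlier work. Ultrapowers were used for this problem by Scanlon \cite{Sca1}. The use of Frobenius as a Hecke operator follows Moonen \cite{Moo} and Yafaev \cite{Yaf}, and the use of Galois elements close to $1$ follows Boxall \cite{Box}. Unipotent limits of conjugates of a torus appear in \cite{EMS}.

\subsubsection*{Possible generalizations}
Our constants are not effective. The second step uses that $Z$ is algebraic, so we do not extend the version for formal subschemes that is also proved in \cite{Qiu}. We do not describe the limits of special points that are not $p$-regular.

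\subsection{Uniform bounds}
Let $\Sigma$ be the set of $p$-regular special points of $S$, and let $f\colon S\to\BP^{m-1}$ be any morphism over $\Qb$. For a linear form $\lambda$ in $m$ variables put $|\lambda|(x)=|\lambda(v)|$, where $v$ is a vector of norm $1$ representing $f(x)$. By the Veronese embedding this covers polynomials of any fixed degree.

\begin{thm}\label{uniform}
There is $c\in(0,1]$, independent of $\lambda$ and $\Omega$, such that the following hold.

(1) For every $\lambda$ over $\Omega$, the nonzero values of $|\lambda|$ on $\Sigma$ lie in at most $m$ intervals of the form $[cb,b]$ with $b>0$.

(2) For every finite extension $k$ of $\BQ_p$ there is a finite set $\Sigma_k\subset\Sigma$ with this property: for every $\lambda$ over $k$ and every $x\in\Sigma$ with $|\lambda|(x)\neq0$, some $x_0\in\Sigma_k$ satisfies
\[c\,|\lambda|(x_0)\leq|\lambda|(x)\leq c^{-1}|\lambda|(x_0).\]

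(3) For every $\varepsilon>0$ there is $c_\varepsilon>0$ such that, for every $\lambda$ over $\BZ$ and every $x\in\Sigma$,
\[|\lambda|(x)=0\qquad\text{or}\qquad|\lambda|(x)\geq c_\varepsilon\hgt(\lambda)^{-m-\varepsilon}.\]
Here $\hgt(\lambda)$ is the largest archimedean absolute value of a coefficient of $\lambda$.
\end{thm}

\begin{rmk}
The exponent $m$ cannot be lowered in general. Take $f=(1:j:\dots:j^{m-1})$ on the modular curve, a CM point $x$ with $[\BQ(j(x)):\BQ]\geq m$, and a prime $p$ that splits completely in its ring class field. Then $x$ is ordinary and $j(x)\in\BZ_p$. For every integer $B\geq1$, the box principle gives $\lambda$ with $\hgt(\lambda)\leq B$ and $0<|\lambda|(x)\leq pB^{-m}$.
\end{rmk}

\subsubsection*{Idea of the proof of Theorem \ref{uniform}}
We apply the result over $\Qb$ to determinants on the powers of $S$. It shows that the linear spaces spanned by points of $f(\Sigma)$ are uniformly separated. This is a metric form of automatic uniformity \cite{Sca3}. It also gives the passage from $\Qb$ to $\Omega$ in Theorem \ref{main}.

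\subsection{Organization of the paper}
Section \ref{prelim} sets up limits and the arithmetic of special points. Section \ref{frames} contains the $p$-adic Hodge theory. Section \ref{limits} determines the limits of $p$-regular points. Theorem \ref{uniform} is deduced in Section \ref{pfuniform}, and Theorem \ref{main} in Section \ref{pfmain}.

\section{Limits and special points}\label{prelim}

\subsection{Limits of bounded sequences}\label{ultra}
Let $Y$ be a variety over $\Qb$ or $\Qb_p$. A subset of $Y(\Qb_p)$ is \emph{bounded} if it is a finite union of sets $B_i$, where $B_i$ lies in an affine open $Y_i$ and each regular function on $Y_i$ is bounded on $B_i$. Boundedness is preserved by images, and by preimages under proper morphisms \cite[\S2.6]{BG}.

Fix a nonprincipal ultrafilter on the positive integers. The words ``almost all $n$'' and all limits refer to it. Let $\CO$ be the ring of bounded sequences in $\Qb_p$, two sequences being identified when they agree for almost all $n$. It is a valuation ring containing $\Qb_p$, and its maximal ideal consists of the sequences tending to $0$. Its fraction field is algebraically closed. Hence it is henselian and its residue field $\kappa$ is algebraically closed.

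A bounded sequence $(y_n)$ in $Y(\Qb_p)$ defines a point of $Y(\CO)$, and every point of $Y(\CO)$ arises in this way. Write $\bar y\in Y(\kappa)$ for its reduction. The \emph{limit} $\lim y_n$ is the point of the scheme $Y$ underlying $\bar y$. A function regular at the limit vanishes there if and only if its values at the $y_n$ tend to $0$. Limits commute with morphisms. By Hensel's lemma, bounded sequences lift to bounded sequences along smooth surjections. Along a finite \'etale morphism, every point above $\lim y_n$ is the limit of a lift.

For a finite extension $k$ of $\BQ_p$, write $\Gal_k=\Gal(\Qb_p/k)$.

\begin{lem}\label{galois}
Let $Y$ be a variety over $\Qb$ with a model over a number field contained in $k$, and let $\xi=\lim y_n$. Then $\lim\sigma y_n=\sigma\xi$ for $\sigma\in\Gal_k$. Moreover, there is a finite extension $k'$ of $k$ such that $\lim\sigma_ny_n=\xi$ for every sequence $(\sigma_n)$ in $\Gal_{k'}$.
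\end{lem}

\begin{proof}
The first assertion holds because $\sigma$ preserves absolute values. For the second, let $k'$ contain a number field $E$ over which $Y$ and the closure of $\xi$ are defined. A function over $E$ has the same absolute value at $y_n$ and at $\sigma_ny_n$. So the two limits have the same image in $Y_E$, and $\xi$ is the only point above this image.
\end{proof}

We will use flows of vector fields. Let $Y$ be smooth and affine, $(y_n)$ a bounded sequence, and $\partial_1,\dots,\partial_r$ vector fields. Let $D_n=\sum_i a_{n,i}\partial_i$ with $|a_{n,i}|\leq1$. Choose a finitely generated $\overline{\BZ}_p$-form of the coordinate ring whose elements are integral at all $y_n$. It is preserved by the $p^e\partial_i$ for some $e$. Hence the formula
\[\phi(c_n(s))=\sum_{j\geq0}(D_n^j\phi)(y_n)\frac{s^j}{j!},\qquad \phi\text{ regular on }Y,\]
defines an analytic map $c_n$ on a closed disc whose radius is independent of $n$. We call it the \emph{flow} of $D_n$ from $y_n$. For each $\phi$ we have, uniformly in $n$,
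\begin{equation}\label{taylor}
\phi(c_n(s))=\phi(y_n)+(D_n\phi)(y_n)\,s+O(|s|^2).
\end{equation}

\begin{lem}\label{torsion}
Let $(x_n)$ be a bounded sequence of torsion points in the fibers of an abelian scheme or a torus over a smooth variety. If $\lim x_n$ lies on the zero section, then so do almost all $x_n$.
\end{lem}

\begin{proof}
The origins of the fibers through the $x_n$ form a bounded sequence with reduction $\bar x$. Apply the construction above to these origins and a local basis of invariant vertical vector fields. It shows that the exponential maps of the fibers converge on balls of a fixed radius, with uniformly bounded expansions. By the inverse function theorem, on balls of a smaller fixed radius they are isomorphisms onto neighborhoods of the origins of a fixed size. These neighborhoods are torsion-free groups, and they contain $x_n$ for almost all $n$.
\end{proof}

\subsection{Frobenius tori}
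We follow \cite{Pin} and \cite[\S2]{Gao} for mixed Shimura data, and regard $X$ as a conjugacy class of homomorphisms. Let $W$ be the unipotent radical of $P$, let $U\subset W$ be its part of weight $-2$, and put $G=P/W$. As in \cite[Definition 2.1]{Gao}, the connected center of $G$ is an almost direct product of a split torus and a $\BQ$-torus of compact type. This normalization loses no connected mixed Shimura varieties. Each $T_h$ is then such a product too, and so is each quotient of $T_h$. The rational points of these tori are therefore discrete in their finite adelic points.

We write $S=S_K=P(\BQ)\backslash X\times P(\BA_f)/K$ and $S_\infty=\varprojlim S_K=P(\BQ)\backslash X\times P(\BA_f)$. Both theorems descend along the finite maps given by a change of level. So we assume from now on that $K$ is neat. Limits in $S$ are taken in the scheme over $\Qb$.

Fix a finite Galois extension $F$ of $\BQ_p$ that splits every torus in $P_{\BQ_p}$. It exists because these tori split over extensions of bounded degree. For a special point $[h,g]$ put
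\[\nu_h=\prod_{\tau\in\Gal(F/\BQ_p)}\tau\mu_h.\]
Then $\Phi_h$ is the smallest $\BQ$-torus through which $\nu_h$ factors.

\begin{lem}\label{regular}
Let $x=[h,g]$ be a special point.

(1) The following are equivalent: $x$ is $p$-regular; $\mu_h$ is central in $Z_P(\Phi_h)$; every weight of $T_h$ on $\Lie P$ that is trivial on $\Phi_h$ is trivial.

(2) The property of being $p$-regular passes to subdata containing $h$, to quotient data, and to products.

(3) We have $Z_P(\Phi_h)\cap W=1$. The point $x$ is $p$-regular if and only if its image in the pure Shimura variety of $G$ is.
\end{lem}

\begin{proof}
Centralizers of tori in $P$ are connected. The center of $Z_P(\Phi_h)$ is defined over $\BQ$, so it contains $T_h$ as soon as it contains the image of $\mu_h$. This proves (1). A morphism of data maps $T_h$ and $\Phi_h$ onto the corresponding tori of the image of $h$. So (2) follows from the last condition in (1).

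The average of the $\Gal(\Qb/\BQ)$-conjugates of $\mu_h$ is its projection to the split part of $T_h$. In additive notation this projection is $(\mu_h+\bar\mu_h)/2$. Averaging $\nu_h$ instead, we see that the weight cocharacter factors through $\Phi_h$. It fixes no nonzero vector of $\Lie W$, and (3) follows.
\end{proof}

\begin{lem}\label{examples}
(1) A CM point $A$ of a Siegel moduli space, with reduction $\bar A$ over $\overline{\mathbb F}_p$, is $p$-regular if and only if $\End(A)_\BQ=\End(\bar A)_\BQ$.

(2) On a Shimura variety of Hodge type whose group is unramified at $p$, every $\mu$-ordinary CM point is $p$-regular. In particular this holds for the ordinary CM points of a Siegel moduli space.
\end{lem}

\begin{proof}
By the Shimura--Taniyama formula, the Newton cocharacter of the reduction is $\nu_h/[F:\BQ_p]$. Also, a sufficiently divisible power of its Frobenius endomorphism generates a Zariski dense subgroup of $\Phi_h$; compare Lemma \ref{weil}.

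(1) Let $V=H_1(A,\BQ)$. By Tate's theorem, $\End(\bar A)_\BQ$ has the same dimension as the commutant of $\Phi_h$ in $\End(V)$. The commutant of $T_h$ is $\End(A)_\BQ$. The nontrivial weights of $T_h$ on $\End(V)$ and on $\Lie\mathrm{GSp}(V)$ are the same, so Lemma \ref{regular} (1) applies.

(2) Choose a maximal torus containing $T_h$ and a Weyl chamber for which $\nu_h$ is dominant. The $\mu$-ordinary Newton point is the average of the dominant conjugates of the $\tau\mu_h$. Each dominant conjugate exceeds $\tau\mu_h$ by a sum of positive coroots. So at a $\mu$-ordinary point all $\tau\mu_h$ are dominant. A root orthogonal to $\nu_h$ is then orthogonal to $\mu_h$, and $\mu_h$ is central in $Z_P(\Phi_h)$.
\end{proof}

\subsection{The local reciprocity law}
For a finite extension $k$ of $F$, let $\CW_k\subset\Gal_k$ be the Weil group and $a_k\colon\CW_k\to k^\times$ the reciprocity map, which is surjective. Put
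\[r_{h,k}=\mathrm{N}_{k/\BQ_p}\circ\mu_h\colon k^\times\to T_h(\BQ_p).\]
We normalize the sign of $a_k$ so that the reciprocity law of the canonical model \cite[Chapter 11]{Pin} reads
\begin{equation}\label{rec}
\sigma[h,g]=[h,\,r_{h,k}(a_k(\sigma))\,g]\quad\text{in }S_\infty,\qquad\sigma\in\CW_k.
\end{equation}
Note that $r_{h,F}(a)=\nu_h(a)$ for $a\in\BQ_p^\times$. Since $\CW_F$ is dense in $\Gal_F$, formula \eqref{rec} shows that $\Sigma$ is stable under $\Gal_F$.

\begin{lem}\label{weil}
Let $[h,g]\in S_K$ be special. For every sufficiently large $k$ there is a homomorphism $\gamma\colon k^\times\to\Phi_h(\BQ)$, trivial on units and with Zariski dense image, such that $\gamma(a)^{-1}r_{h,k}(a)\in gKg^{-1}$ for all $a\in k^\times$.
\end{lem}

\begin{proof}
Let $T=T_h$ and $K_T=T(\BA_f)\cap gKg^{-1}$. Then $T(\BQ)\cap K_T=1$, and $T(\BQ)K_T$ is open of finite index in $T(\BA_f)$. We have $r_{h,k}=r_{h,F}\circ\mathrm{N}_{k/F}$. So for large $k$ this map sends $k^\times$ into $T(\BQ)K_T$ and the units into $K_T$. Let $\gamma$ be its projection to $T(\BQ)$, and let $\pi$ be the image of a uniformizer under $\gamma$.

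For a character $\chi$ of $T$, the $p$-adic valuation of $\chi(\pi)$ is a positive multiple of $\langle\chi,\nu_h\rangle$. Hence $\nu_h$ factors through the Zariski closure of $\pi^\BZ$. This closure is a $\BQ$-group, so it contains $\Phi_h$. The same formula shows that the image of $\pi$ lies in a compact subgroup of $(T/\Phi_h)(\BA_f)$, so it has finite order. Enlarging $k$ once more makes this image trivial.
\end{proof}

\subsection{Boundedness of special points}

\begin{lem}\label{bounded}
The special points form a bounded subset of $S(\Qb_p)$.
\end{lem}

\begin{proof}
Bakker and Tsimerman \cite[Theorem 1]{BT} show that a pure Shimura variety has a model on which all special points are integral. This is the pure case.

In general, we may assume that $P$ is the generic Mumford--Tate group on $X$. Write $P=W\rtimes G$, with $W=U\times(W/U)$ as in \cite[\S2.2]{Gao}. We may assume that $K=K_W\rtimes K_G$, where $K_W$ is a product of lattices in the two factors. In the tower $S\to S/U\to S/W$ of quotients, the second map is proper. The first is a torsor under a split torus $\mathbb G_m^r$ on each component \cite[Chapter 3]{Pin}.

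Let $\alpha$ be the automorphism of $P$ that is $4$ on $U$, is $2$ on $W/U$, and is the identity on $G$. It induces an endomorphism of $S$ over $S/W$ with $\alpha(t\cdot x)=t^4\cdot\alpha(x)$ for $t\in\mathbb G_m^r$. Every $\BQ$-torus of $P$ is conjugate under $W(\BQ)$ into $G$. So a special point can be written $[h,wg]$ with $T_h\subset G$, $w\in W(\BA_f)$ and $g\in G(\BA_f)$. The elements $\alpha^j(w)$, $j\geq0$, stay in a compact set. Hence the point has a finite forward orbit under $\alpha$.

Let $B\subset(S/U)(\Qb_p)$ be the preimage of the set of special points of $S/W$. It is bounded and stable under $\alpha$. Partition it into finitely many pieces, each bounded in an affine open on which the torsor is trivial. For $x\in S$ above $B$, let $\ell(x)\in\BR^r$ be the vector of logarithms of the absolute values of its torus coordinates. Then $\|\ell(\alpha x)-4\ell(x)\|\leq C$ for a constant $C$. A point with finite forward orbit therefore has $\|\ell(x)\|\leq C/3$.
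\end{proof}

\section{De Rham frames at special points}\label{frames}

In this section $P=G$ is reductive and $\fg=\Lie G$. Let $(H,X_H)$ be a subdatum, and assume that the levels are such that its Shimura variety $S'$ is a closed subvariety of $S$. We show that $p$-regular points cannot approach $S'$ from outside.

\subsection{The bundle of frames}\label{bundle}
A representation $V$ of $G$ gives a $p$-adic local system $V_\et$ on $S$ and an algebraic filtered vector bundle $V_\dR$ with flat connection. By \cite[Theorem 1.2]{LZ} and \cite[Theorem 5.3.1]{DLLZ}, the local system $V_\et$ is de Rham and $D_\dR(V_\et)\cong V_\dR$. This isomorphism is compatible with filtrations, connections, tensor products, Hecke operators and morphisms of data.

Let $\CP\to S_{\Qb_p}$ be the $G$-torsor of \emph{frames}, that is, of tensor isomorphisms between $V\mapsto V_{\dR,x}$ and $V\mapsto V_{\Qb_p}$. It has a flat connection. The Hodge filtration gives a morphism $\per\colon\CP\to\Fl$ to the compact dual of $X$. Since $X$ is open in its compact dual, the derivative of $\per$ maps each horizontal tangent space isomorphically onto a tangent space of $\Fl$. The same holds for the corresponding objects $\CP'\subset\CP|_{S'}$ and $\Fl'\subset\Fl$ attached to $H$. Here $\Fl'$ is a closed $H$-orbit.

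We identify a cocharacter with its derivative in $\fg$. Let $\CC\subset\fg$ be the conjugacy class of the Hodge cocharacters, and $\Fil\colon\CC\to\Fl$ the $G$-equivariant map sending a cocharacter to its filtration.

Let $x=[h,g]$ be special, and take $k$ and $\gamma$ as in Lemma \ref{weil}. The point $[h,g]$ of $S_\infty$ identifies $V_{\et,x}$ with $V_{\BQ_p}$. By \eqref{rec}, the group $\CW_k$ acts on it through
\begin{equation}\label{rep}
a\longmapsto g_p^{-1}\gamma(a)^{-1}r_{h,k}(a)\,g_p,\qquad a\in k^\times.
\end{equation}
So $g_p^{-1}T_hg_p$ acts on this Galois representation, and hence on $V_{\dR,x}$. In a frame $e$ at $x$ we obtain an embedding $i_e\colon T_h\to G$ over $\Qb_p$. By compatibility with the subdatum $(T_h,\{h\})$, it is conjugate to the inclusion, and
\begin{equation}\label{split}
\per(e)=\Fil(i_e(\mu_h)).
\end{equation}

Let $\varpi$ be a uniformizer of $k$ and $\pi=\gamma(\varpi)$. Up to conjugation by $g_p$, the character \eqref{rep} is the product of two characters. One is the image of the Lubin--Tate character of $\varpi$ under $r_{h,k}$. The other is unramified and sends $\varpi$ to $\pi^{-1}r_{h,k}(\varpi)$. So \eqref{rep} is crystalline, and its linear Frobenius acts in the frame $e$ as $i_e(\pi)^{\pm1}$; see \cite[Proposition B.4]{Con}. Here the \emph{linear Frobenius} is the power of $\varphi$ given by the residue degree of $k$. By Lemma \ref{weil}, it generates a Zariski dense subgroup of $i_e(\Phi_h)$.

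\subsection{Boundedness of Hodge cocharacters}
The cocharacters $g_p^{-1}\mu_hg_p$ in the \'etale realization become unbounded as the conductor at $p$ grows. This does not happen in the de Rham realization.

\begin{lem}\label{mubounded}
Let $(e_n)$ be a bounded sequence of frames at special points $x_n=[h_n,g_n]$. Then the $\mu_n=i_{e_n}(\mu_{h_n})$ lie in a fixed bounded subset of $\fg(\Qb_p)$ for almost all $n$.
\end{lem}

\begin{proof}
Let $\omega$ generate the kernel of $\theta\colon A_{\inf}\to\CO_{\BC_p}$. On the pro-\'etale site of $S$, localized over $\BC_p$, consider
\[\BM_0=(\fg_\dR\otimes\CO\BB_\dR^+)^{\nabla=0}.\]
By \cite[Theorems 7.2 and 7.6]{Sch} it is a locally free $\BB_\dR^+$-module, and
\[\BM_0/\omega\BM_0=\fg_\dR\otimes\widehat{\CO}_S,\qquad\BM_0[1/\omega]=\fg_\et\otimes\BB_\dR.\]
At a $\BC_p$-point above $x\in S(\Qb_p)$ it specializes to the lattice $\fg_{\dR,x}\otimes B_\dR^+$ in $\fg_{\et,x}\otimes B_\dR$.

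The $x_n$ lie in a quasi-compact open set. So we can choose an affinoid perfectoid $\Spa(R,R^+)$ in this site with three properties: it lifts to $S_\infty$; the module $\BM_0$ has a basis $(b_i)$ on it; and almost all $x_n$ lift to $\BC_p$-points $y_n$ of it. We take $[h_n,g_n]$ to be the image of $y_n$ in $S_\infty$. The reductions of the $b_i(y_n)$ modulo $\omega$ are bounded vectors of $\fg_\dR$. It is therefore enough to bound the coordinates of $\mu_n$ in these bases.

The lift to $S_\infty$ trivializes $\fg_\et$, and $F\subset B_\dR^+$. So for some $j\geq0$ we can write every $v\in\fg_F$ as
\[v=\omega^{-j}\sum_i\beta_i(v)\,b_i,\]
with $\BQ_p$-linear maps $\beta_i\colon\fg_F\to\BB_\dR^+(R)$. A lattice $\Lambda\subset\fg_F$ is finitely generated over $\BZ_p$. Hence there is an integer $c$, depending on $\Lambda$, such that
\begin{equation}\label{denominator}
\beta_i(\Lambda)\subset p^{-c}\BA_{\inf}(R^+)+\omega^{j+1}\BB_\dR^+(R)\quad\text{for all }i.
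\end{equation}

Put $\mu_n'=g_{n,p}^{-1}\mu_{h_n}g_{n,p}\in\fg_F$. This vector is Galois invariant. As an element of $\fg_{\dR,x_n}$ it is the vector that $e_n$ identifies with $\mu_n$. Decompose $\fg_F=\fn_n\oplus\mathfrak m_n\oplus\fn_n^-$ into the three weight spaces of $\mu_n'$. By \eqref{split} we can label them so that the corresponding summands of $\fg_{\dR,x_n}$ have filtration degrees $-1,0,1$. The comparison isomorphism at $x_n$ then gives
\[\BM_0(y_n)=\omega^{-1}(\fn_n\otimes_FB_\dR^+)\oplus(\mathfrak m_n\otimes_FB_\dR^+)\oplus\omega(\fn_n^-\otimes_FB_\dR^+).\]
Thus every element of $\mu_n'+\fn_n$ lies in $\BM_0(y_n)$ and is congruent to $\mu_n'$ modulo $\omega\BM_0(y_n)$.

The affine space $\mu_n'+\fn_n$ is the orbit of $\mu_n'$ under the parabolic subgroup with Lie algebra $\mathfrak m_n\oplus\fn_n$. So it is a fiber of a fixed affine bundle $\CC\to\Fl^-$ over $F$, where $\Fl^-$ is a flag variety. This bundle has local sections, and $\Fl^-(F)$ is compact. Hence a single lattice $\Lambda$ meets every $\mu_n'+\fn_n$, say in $v_n$.

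Since $v_n\in\BM_0(y_n)$, the value of $\beta_i(v_n)$ at $y_n$ is divisible by $\omega^j$. We have $A_{\inf}\cap\omega^jB_\dR^+=\omega^jA_{\inf}$. So by \eqref{denominator}, the quotient maps into $p^{-c}\CO_{\BC_p}$ under $\theta$. These images are the coordinates of $\mu_n$.
\end{proof}

\subsection{Parallel transport of Frobenius}

\begin{lem}\label{horizontal}
Let $c$ be a horizontal analytic map from a closed disc $\{|s|\leq\varepsilon\}$ to $\CP$, defined over a finite extension of $\BQ_p$, where $\varepsilon\in p^\BZ$. Suppose that $c(0)\in\CP'$, and that $e=c(s_0)$ is a frame at a special point $[h,g]$ for some $s_0\in\Qb_p$ with $|s_0|<\varepsilon$. Then $i_e(\Phi_h)\subset H$.
\end{lem}

\begin{proof}
Choose $b$ with $|b|=\varepsilon$. The circle $|s-b|=\varepsilon$ contains $0$ and $s_0$, and its ring of functions has the form $k\langle t^{\pm1}\rangle$. Let $V$ be a faithful representation of $G$. The pullback of $V_\et$ to this circle is de Rham, and its connection has a basis of horizontal sections.

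Shimizu's theorem \cite[Theorem 1.9]{Shi} says that such a local system is horizontal semistable after a finite extension of $k$. This means that its periods in the horizontal semistable period ring form a $(\varphi,N)$-module $D$ whose scalar extension to $k$ is the space of horizontal sections. We may assume that $s_0\in k$ and that $k$ is large enough for Lemma \ref{weil}. Specializing period rings at a $k$-point $y$ gives a $\varphi$-equivariant map $D\to D_{\mathrm{st}}(V_{\et,y})$. After extending scalars to $k$ it is the evaluation of horizontal sections at $y$. So it is an isomorphism, and $V_{\et,y}$ is semistable.

Therefore the linear Frobenius has the same matrix in the frames $c(0)$ and $e$. At the point of $S'$ below $c(0)$, it is a tensor automorphism of the de Rham fiber functor on representations of $H$. So this matrix lies in $H$. By \S\ref{bundle}, it generates a Zariski dense subgroup of $i_e(\Phi_h)$.
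\end{proof}

\subsection{Approaching a Shimura subvariety}

\begin{lem}\label{orbits}
Consider the $\mu\in\CC(\Qb_p)$ that are central cocharacters of $Z_G(\Phi)$ for some torus $\Phi\subset H_{\Qb_p}$. They lie in finitely many $H$-orbits, and these orbits are closed in $\fg$.
\end{lem}

\begin{proof}
Fix maximal tori $T_H\subset T_G$ of $H$ and $G$. After conjugating by $H$, we have $\Phi\subset T_H$. Then $T_G$ is a maximal torus of $Z_G(\Phi)$, so $\mu$ lies in the finite set $\CC\cap\Lie T_G$. Let $B\supset T_H$ be a Borel subgroup of $H$. Since $T_H$ fixes $\mu$, the orbit $B\mu$ is an orbit of a unipotent group on an affine variety, so it is closed. Since $H/B$ is proper, $H\mu$ is closed.
\end{proof}

\begin{prop}\label{pure}
Let $(x_n)$ be a sequence of $p$-regular special points of $S$ with $\lim x_n\in S'$. Then $x_n\in S'$ for almost all $n$.
\end{prop}

\begin{proof}
Suppose that $x_n\notin S'$ for almost all $n$. On an affine neighborhood of the limit, choose \'etale coordinates $t_1,\dots,t_d$ such that $S'$ is given by $t_1=\dots=t_r=0$. Write
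\[(t_1(x_n),\dots,t_r(x_n))=s_n(a_{n,1},\dots,a_{n,r}),\qquad\max_i|a_{n,i}|=1.\]
Then $s_n\neq0$ and $s_n\to0$. Put $D_n=\sum_{i\leq r}a_{n,i}\,\partial/\partial t_i$. The flow of $D_n$ from $x_n$ reaches a point $z_n\in S'$ at time $-s_n$, and $\bar z=\bar x$.

Lift $(z_n)$ to a bounded sequence $(e_n')$ in $\CP'$. Let $\widetilde D_n$ be the horizontal lift of $D_n$ to $\CP$, and let $c_n$ be its flow from $e_n'$. Then $e_n=c_n(s_n)$ is a frame at $x_n=[h_n,g_n]$. The sequence $(e_n)$ is bounded, and $\bar e=\bar e'$.

By Lemma \ref{horizontal}, the torus $i_{e_n}(\Phi_{h_n})$ lies in $H$. By $p$-regularity, $\mu_n=i_{e_n}(\mu_{h_n})$ is central in the centralizer of this torus. By Lemma \ref{orbits}, almost all $\mu_n$ lie in one closed $H$-orbit $O\subset\CC$. By Lemma \ref{mubounded} they have a reduction $\bar\mu\in\fg(\kappa)$, and $\bar\mu\in O(\kappa)$ because $O$ is closed. Now \eqref{split} gives
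\[\Fil(\bar\mu)=\per(\bar e)=\per(\bar e')\in\Fl'(\kappa).\]
As $\Fil$ is equivariant, $\Fil(O)\subset\Fl'$. Hence
\begin{equation}\label{inside}
\per(e_n)\in\Fl'\quad\text{for almost all }n.
\end{equation}

On the other hand, the reduction of $(D_n)$ at $\bar x$ is not tangent to $S'$. By \S\ref{bundle}, the image of its horizontal lift under $\per$ is not tangent to $\Fl'$. So there is a local equation $\psi$ of $\Fl'$ near $\per(\bar e)$ such that $\phi=\psi\circ\per$ satisfies $\lim|(\widetilde D_n\phi)(e_n')|>0$. Since $\phi(e_n')=0$, formula \eqref{taylor} gives
\[\phi(e_n)=(\widetilde D_n\phi)(e_n')\,s_n+O(|s_n|^2)\neq0\]
for almost all $n$. This contradicts \eqref{inside}.
\end{proof}

\section{Limits of \texorpdfstring{$p$}{p}-regular points}\label{limits}

\subsection{Statement and first reduction}
We return to an arbitrary mixed Shimura variety. By Lemma \ref{bounded}, every sequence of special points has a limit.

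\begin{thm}\label{limit}
Let $(x_n)$ be a sequence of $p$-regular special points of $S$. The closure $Z$ of $\xi=\lim x_n$ is a special subvariety, and it contains almost all $x_n$.
\end{thm}

Call a special subvariety \emph{proper} if its dimension is less than $\dim S$. A sequence is \emph{strict} if no proper special subvariety contains almost all of its terms. A point of the scheme $S$, or of $S(\BC)$, is \emph{Hodge generic} if it lies on no proper special subvariety.

Among the special subvarieties containing almost all $x_n$, take one of least dimension. It is the image of a component of the mixed Shimura variety of a subdatum, under a finite morphism. We may take the group of this subdatum to be its generic Mumford--Tate group. Lifts of the $x_n$ to this component are $p$-regular and form a strict sequence.

So for the rest of this section we assume that $P$ is the generic Mumford--Tate group on $X$. We must show that the limit of a strict sequence of $p$-regular points is the generic point of a component. This follows from Propositions \ref{stepone} and \ref{steptwo} below.

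For a connected normal $\BQ$-subgroup $N$ of $P$, let $q_N\colon S\to S/N$ be the morphism to the mixed Shimura variety of the quotient datum. It maps components onto components, with equidimensional fibers. It preserves $p$-regular points, strict sequences and Hodge generic points.

\subsection{The limit is Hodge generic}

\begin{prop}\label{stepone}
The limit $\xi$ of a strict sequence of $p$-regular points is Hodge generic.
\end{prop}

\begin{proof}
We use induction on $\dim W$. Suppose that $\xi$ lies on a proper special subvariety. After a Hecke translation, it lies on the image of the mixed Shimura variety $S'$ of a subdatum $(H,X_H)$ with $\dim X_H<\dim X$. By \S\ref{ultra} we may shrink $K$ and lift the sequence, keeping this property.

If $W=1$, we can arrange that $S'\to S$ is a closed immersion \cite[Proposition 1.15]{Del}. Then Proposition \ref{pure} contradicts strictness.

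Suppose that $W\neq1$. Let $N\subset W$ be a minimal nontrivial normal $\BQ$-subgroup of $P$, chosen inside $U$ if $U\neq1$. It is commutative. By induction $q_N(\xi)$ is Hodge generic, so $HN=P$. Then $H\cap N$ is normal in $P$ and differs from $N$. Hence it is trivial, and $P=N\rtimes H$.

Shrink $K$ to a group of the form $K_N\rtimes K_H$. Then $S\to S/N$ is a torus or an abelian scheme, with zero section $S'$ and with group law induced by that of $N$ \cite[Chapter 3]{Pin}. A $\BQ$-torus of $P$ is conjugate under $N(\BQ)$ into $H$. So a special point has the form $[h,wg]$ with $h\in X_H$, $w\in N(\BA_f)$ and $g\in H(\BA_f)$. A multiple of $w$ lies in $gK_Ng^{-1}$, so the point is torsion in its fiber. By Lemma \ref{torsion}, almost all $x_n$ lie on $S'$. This again contradicts strictness.
\end{proof}

\subsection{Results of Andr\'e, Gao, Ratner and Tomanov}
Let $Z\subset S_\BC$ be an irreducible closed subvariety that lies on no proper special subvariety. Its points that are not Hodge generic lie on countably many smaller subvarieties. We will use three known results.

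\begin{thm}[{\cite{And}, \cite[\S\S3, 8]{Gao}}]\label{monodromy}
Let $M$ be the identity component of the Zariski closure of the monodromy group of the smooth locus of $Z$. Then $M$ is normal in $P$, and $Z$ lies in the image of an orbit of $M(\BR)^+(M\cap U)(\BC)$ in $X$.
\end{thm}

The space $X$ is open in an algebraic $P(\BC)$-homogeneous space $X^\vee$. An irreducible algebraic subset of $X$ is an analytic component of the intersection of $X$ with a closed subvariety of $X^\vee$. The next statement is the Ax--Lindemann theorem, combined with the description of the weakly special subvarieties through a Hodge generic point.

\begin{thm}[{\cite[Theorem 1.2 and \S5]{Gao}}]\label{ax}
Suppose that $Z$ contains the image of an irreducible algebraic subset of $X$ of positive dimension, and that this image contains a Hodge generic point $z$. Then there is a connected normal $\BQ$-subgroup $N$ such that the fibers of $q_N$ have positive dimension and $Z$ contains the component through $z$ of a fiber of $q_N$.
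\end{thm}

\begin{thm}[{\cite{Rat}, \cite[Theorem 1]{Tom}}]\label{ratner}
Let $Q$ be a connected linear $\BQ$-group without nontrivial characters, and let $\Gamma\subset Q(\BQ)$ be commensurable with $Q(\BZ[1/p])$. Let $u\colon\BQ_p\to Q(\BQ_p)$ be a unipotent one-parameter subgroup. Then there is a connected $\BQ$-subgroup $L\subset Q$ containing the image of $u$ with the following property. The closure of $\Gamma u(\BQ_p)$ in $Q(\BR)\times Q(\BQ_p)$ is $\Gamma L'$, where $L'$ has finite index in $L(\BR)\times L(\BQ_p)$.
\end{thm}

\subsection{A Hodge generic limit is generic}

\begin{prop}\label{steptwo}
Let $(x_n)$ be a sequence of $p$-regular points whose limit $\xi$ is Hodge generic. Then the closure $Z$ of $\xi$ is a component of $S$.
\end{prop}

\begin{proof}
We use induction on $\dim X$, the case of dimension $0$ being trivial. We may assume that $K=K^pK_p$. The tower
\[\widetilde S=\varprojlim_{K_p'\subset K_p}S_{K^pK_p'}\]
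is a $K_p$-torsor over $S$. It has a right action of $P(\BQ_p)$ that commutes with $\Gal_F$. Lift $x_n$ to $\tilde x_n=[h_n,g_n]\in\widetilde S$. The limits at the finite levels define a point $\tilde\xi$ of $\widetilde S$, with closure $\widetilde Z$. Its stabilizer $\Theta$ is a closed subgroup of $P(\BQ_p)$, and hence a $p$-adic Lie group.

If $b_n\to b$ in $P(\BQ_p)$, then $\lim\tilde x_nb_n=\tilde\xi b$, because for each $K_p'$ we have $b_nK_p'=bK_p'$ for almost all $n$. Put $\nu_n=g_{n,p}^{-1}\nu_{h_n}g_{n,p}$. By \eqref{rec},
\begin{equation}\label{move}
\sigma\tilde x_n=\tilde x_n\,\nu_n(a)\qquad\text{if }\sigma\in\CW_F\text{ and }a_F(\sigma)=a\in\BQ_p^\times.
\end{equation}

\emph{Step 1. The proposition holds if $\Theta$ contains a nontrivial unipotent one-parameter subgroup $u$.}

Let $z\in Z(\BC)$ be Hodge generic, and lift it to $[y,g]\in\widetilde Z(\BC)$. The Mumford--Tate group of $y$ is $P$. Let $\Gamma$ be the group of elements of $P^\der(\BQ)$ whose prime-to-$p$ component lies in $gK^pg^{-1}$. The map
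\[P^\der(\BR)\times P^\der(\BQ_p)\to S(\BC),\qquad(a,b)\mapsto[ay,bg],\]
is continuous and left $\Gamma$-invariant. It sends $g_pu(\BQ_p)g_p^{-1}$ into the closed set $Z(\BC)$. By Theorem \ref{ratner}, there is a connected $\BQ$-subgroup $L$, containing a nontrivial unipotent element over $\BQ_p$, such that $[L(\BR)^+y,g]\subset Z(\BC)$.

If $L(\BR)^+$ fixed $y$, the centralizer of $L$ would contain the Mumford--Tate group of $y$, and $L$ would be central. But the center of $P$ has no nontrivial unipotent element. So $L(\BC)y\subset X^\vee$ has positive dimension. A holomorphic function near $1\in L(\BC)$ that vanishes on $L(\BR)^+$ vanishes identically. Hence the preimage of $Z$ in $X$ contains a neighborhood of $y$ in $L(\BC)y$. It therefore contains an irreducible algebraic subset of positive dimension through $y$, and Theorem \ref{ax} applies at $z$.

There are only countably many $\BQ$-subgroups. So a single $N$ works for a Zariski dense set of points $z$. Let $\delta>0$ be the dimension of the fibers of $q_N$. Then $\dim Z=\dim q_N(Z)+\delta$. By induction $\dim q_N(Z)=\dim X-\delta$, so $Z$ is a component.

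From now on we assume that $\Theta$ contains no such subgroup $u$.

\emph{Step 2. The cocharacters $\nu_n$ converge.}

Fix a faithful representation of $P$, and let $E_n\in\Lie P(\BQ_p)$ be the derivative of $\nu_n$. It is diagonalizable. Its eigenvalues are sums of $[F:\BQ_p]$ weights of the Hodge cocharacter, so they lie in a fixed finite set of integers.

Suppose that $\|E_n\|\to\infty$. Choose $\epsilon_n\to0$ in $\BQ_p$ with $\|\epsilon_nE_n\|=1$. Then $\epsilon_nE_n$ converges to a nonzero nilpotent element $E$. Fix $t\in\BQ_p$ and put $a_n=\exp(t\epsilon_n)$, so that $a_n\to1$. The matrices $t\epsilon_nE_n$ are bounded and a fixed power of them tends to $0$. So their exponential series converge uniformly, and
\[\nu_n(a_n)=\exp(t\epsilon_nE_n)\to\exp(tE).\]

Fix a finite level, and let $k'\supset F$ be the field given by Lemma \ref{galois} at that level. The norms from $k'$ form an open subgroup of $F^\times$. So for almost all $n$ there is $\sigma_n\in\CW_{k'}$ with $a_F(\sigma_n)=a_n$. Taking limits in \eqref{move}, we find that $\tilde\xi$ and $\tilde\xi\exp(tE)$ agree at that level. The level and $t$ were arbitrary, so $\exp(\BQ_pE)\subset\Theta$. This contradicts our assumption.

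Thus $E_n$ converges, and $\nu_n$ converges to a cocharacter $\nu$ of $P_{\BQ_p}$. On any given representation, $\nu_n$ and $\nu$ have the same weights for almost all $n$.

\emph{Step 3. A connected normal $\BQ$-subgroup $M$ of $P$ that is centralized by $\nu$ is central.}

Comparing weights on $\Lie M$, we see that $\nu_n$ centralizes $M$ for some $n$. As $M$ is normal, so does $\nu_{h_n}$. The centralizer of $M$ is defined over $\BQ$, so it contains $\Phi_{h_n}$. By $p$-regularity it contains $T_{h_n}$. This centralizer is normal in $P$, so every element of $X$ factors through it. Hence it equals $P$.

\emph{Step 4. Conclusion.}

Choose $\sigma\in\CW_F$ with $a_F(\sigma)=p$. By \eqref{move} and Lemma \ref{galois},
\begin{equation}\label{frob}
\sigma^j\tilde\xi=\tilde\xi\,\nu(p)^j\quad\text{for all }j\in\BZ.
\end{equation}
The points $\sigma\tilde\xi$ and $\tilde\xi$ have the same stabilizer, so $\nu(p)$ normalizes $\Theta$. Hence $\Lie\Theta$ is a sum of weight spaces of $\nu$. Suppose that it contains a vector $E\neq0$ of nonzero weight. Then $E$ is nilpotent, and $\exp(tE)\in\Theta$ for small $t$. Conjugating by powers of $\nu(p)$ gives this for all $t$, contrary to our assumption. So $\nu$ centralizes $\Lie\Theta$, and therefore an open subgroup of $\Theta$.

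The group $\Theta\cap K_p$ is the Galois group of $\widetilde Z\to Z$ at the generic point. So it is conjugate to the $p$-adic closure of the monodromy group of the smooth locus of $Z(\BC)$. Hence $\nu$ centralizes the normal subgroup $M$ of Theorem \ref{monodromy}. By Step 3, $M$ is central. By Theorem \ref{monodromy}, $Z$ is a point.

Now $\tilde\xi=[y,g]$, where $y$ has Mumford--Tate group $P$. An element of $\Theta$ is conjugate to an element of $P(\BQ)$ fixing $y$, so it is central. Some power $\sigma^{j}$ with $j>0$ fixes $\xi\in S(\Qb)$. By \eqref{frob}, all powers of $\nu(p)^{j}$ lie in $\Theta K_p$, which is bounded modulo the center. So $\nu$ is central. By Step 3 with $M=P$, the group $P$ is commutative. Then $X$ is a point, and $Z$ is a component.
\end{proof}

This completes the proof of Theorem \ref{limit}.

\section{Proof of Theorem \ref{uniform}}\label{pfuniform}

\subsection{Determinants}
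Let $\Sigma^1\subset\Qb_p^{\,m}$ be the set of vectors of norm $1$ that represent points of $f(\Sigma)$. Call a linear subspace of $\Qb_p^{\,m}$ \emph{special} if it is spanned by elements of $\Sigma^1$.

\begin{lem}\label{minors}
There is $c\in(0,1]$ such that every nonzero minor of a matrix with columns in $\Sigma^1$ has absolute value at least $c$.
\end{lem}

\begin{proof}
There are finitely many choices of $r\leq m$ rows. Fix one. The vanishing of the corresponding $r\times r$ minor defines a closed subvariety $Y$ of the mixed Shimura variety $S^r$ over $\Qb$. The points of $\Sigma^r$ are $p$-regular by Lemma \ref{regular}. If the minor tends to $0$ along a sequence in $\Sigma^r$, then the limit of the sequence lies on $Y$. By Theorem \ref{limit}, almost all of its terms lie on $Y$. So the nonzero values are bounded below.
\end{proof}

\subsection{End of the proof}
We take $c$ as in Lemma \ref{minors}.

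(1) For a special subspace $L$, let $b(L)$ be the supremum of $|\lambda(v)|$ over the $v\in L$ with $\|v\|\leq1$. Let $v_1,\dots,v_r\in\Sigma^1$ be a basis of $L$. By Cramer's rule and Lemma \ref{minors}, the coordinates of such a $v$ in this basis have absolute value at most $c^{-1}$. Hence
\begin{equation}\label{basis}
c\,b(L)\leq\max_j|\lambda(v_j)|\leq b(L).
\end{equation}

Let $L_0$ be the span of $\Sigma^1$. As long as $b(L_i)\neq0$, let $L_{i+1}$ be the span of
\[\{v\in\Sigma^1\cap L_i:\ |\lambda(v)|<c\,b(L_i)\}.\]
By \eqref{basis}, $L_{i+1}\neq L_i$. So the chain reaches a subspace on which $\lambda$ vanishes after at most $m$ steps. If $v\in\Sigma^1$ and $\lambda(v)\neq0$, then $v\in L_i\setminus L_{i+1}$ for some $i$, and
\begin{equation}\label{interval}
c\,b(L_i)\leq|\lambda(v)|\leq b(L_i).
\end{equation}
This proves (1).

(2) Enlarge $k$ so that it contains $F$ and a field of definition of $f$. Then $\Sigma^1$ is stable under $\Gal_k$. If $\lambda$ is defined over $k$, each $L_i$ is stable under $\Gal_k$, so it is defined over $k$.

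We claim that only finitely many special subspaces are defined over $k$. Let $L\neq L'$ be special of the same dimension $r$. Choose a basis $v_1,\dots,v_r\in\Sigma^1$ of $L$, and $v\in\Sigma^1\cap L'$ outside $L$. The maximal minors of $(v_1,\dots,v_r,v)$ do not change when $v$ is replaced by $v-w$ with $w\in L$. So $\|v-w\|\geq c$ for all $w\in L$. Thus special subspaces are uniformly separated in the Grassmannian. The $k$-points of the Grassmannian form a compact space, and the claim follows.

Choose a basis in $\Sigma^1$ for each of these subspaces, and let $\Sigma_k\subset\Sigma$ be a finite set of points giving all these basis vectors. Then (2) follows from \eqref{basis} and \eqref{interval}.

(3) By (2) with $k=\BQ_p$, it is enough to treat a single point $x$. Represent $f(x)$ by $\alpha\in\Qb^{\,m}$. We must bound the nonzero values $|a\cdot\alpha|$, for $a\in\BZ^m$, from below by a constant times $\hgt(a)^{-m-\varepsilon}$.

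This is a standard consequence of Schlickewei's $p$-adic subspace theorem \cite[\S7.2]{BG}. Say $\alpha_1\neq0$. Take the forms $a_1,\dots,a_m$ at infinity and $a\cdot\alpha,a_2,\dots,a_m$ at $p$. If $|a\cdot\alpha|<\hgt(a)^{-m-\varepsilon}$, the product of their absolute values is less than $\hgt(a)^{-\varepsilon}$. By the subspace theorem, such $a$ lie in finitely many proper rational subspaces. Choose a $\BZ$-basis of the integer points of each, and apply induction on $m$. \qed

\section{Proof of Theorem \ref{main}}\label{pfmain}

\subsection{Points that are \texorpdfstring{$p$}{p}-regular}
Choose nonzero homogeneous polynomials $Q_1,\dots,Q_s$, with coefficients of absolute value at most $1$, that cut out the closure of $Z$ in the projective space. Apply Theorem \ref{uniform} (1) to the Veronese embeddings of the corresponding degrees. It shows that the nonzero values of $|Q_i|$ on $\Sigma$ have a positive lower bound. If $x\in\Sigma$ is not on $Z$, some $Q_i$ does not vanish at $x$, and $d(x,Z)\geq|Q_i|(x)$. This proves (1).

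For Corollary \ref{kuga}, let $G\subset\mathrm{GSp}(V)$ be the group of $S_0$. The $r$-th fiber power of the universal abelian scheme is a mixed Shimura variety for $V^r\rtimes G$. Its special points are the torsion points over CM points. Now apply Lemma \ref{regular} (3), Lemma \ref{examples} (2), and part (1) of the theorem.

\subsection{Points that are not \texorpdfstring{$p$}{p}-regular}
Let $x=[h,g]$ be special and not $p$-regular, and put $M=Z_P(\Phi_h)$. By Lemma \ref{regular} (1), $h$ does not centralize $M$. So the orbit $M(\BR)^+h\subset X$ has positive dimension. Consider the special points
\[x_b=[h,bg],\qquad b\in M(\BA_f^p).\]
They lie in the prime-to-$p$ Hecke orbit of $x$.

They are all defined over one $p$-adic field. Indeed, take $k$ and $\gamma$ as in Lemma \ref{weil}, and let $\sigma\in\CW_k$ and $a=a_k(\sigma)$. The element $b$ commutes with $r_{h,k}(a)$, which is supported at $p$, and with $\gamma(a)\in\Phi_h(\BQ)$. So in $S_K$ we have
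\[\sigma x_b=[h,b\,r_{h,k}(a)g]=[h,b\,\gamma(a)g]=[h,\gamma(a)bg]=x_b.\]

There are infinitely many of them. Indeed, let $q\in M(\BQ)$ have $p$-component in $gKg^{-1}$, and let $b$ be its prime-to-$p$ component. Then $x_b=[h,qg]=[q^{-1}h,g]$. Since $M$ is unirational over $\BQ$, the closure of $M(\BQ)$ in $M(\BR)\times M(\BQ_p)$ is an open subgroup. So these $q$ approximate every element of $M(\BR)^+$. The uniformization map is locally injective, so we obtain infinitely many points.

By Lemma \ref{bounded}, the $x_b$ form an infinite bounded subset of $S(k)$. Since $k$ is locally compact, this subset has an accumulation point $z\in S(k)$. This proves (2). \qed

\end{document}
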